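\documentclass[11pt]{amsart}

\usepackage{amssymb}

\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{universaltheorem}{Theorem~\ref{thm:universal}}
\newtheorem*{retracttheorem}{Theorem~\ref{thm:retract}}
\newtheorem*{treetheorem}{Theorem~\ref{thm:trees}}
\numberwithin{equation}{section}

\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\genus}{\operatorname{genus}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\FF}{\mathcal{F}}

\begin{document}

\title{Universality for spaces of Heegaard splittings}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For a Heegaard surface $\Sigma$ in a closed hyperbolic $3$-manifold, the
space of surfaces isotopic to $\Sigma$ is a classifying space for the
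Goeritz group. We prove that every finite connected complex receives a map
from one of these spaces that is surjective on fundamental groups and split
surjective on homology with all local coefficients. We also show that the
commutator subgroup of every right-angled Coxeter group is a retract of a
Goeritz group, and that every finite rooted tree, with prescribed edge
lengths, occurs in the stabilization tree of a hyperbolic $3$-manifold.
\end{abstract}

\maketitle

Let $\Sigma$ be a Heegaard surface in a closed orientable $3$-manifold $M$.
J.~Johnson and D.~McCullough~\cite{JM} introduced the space of Heegaard
splittings $\HH(M,\Sigma)=\Diff(M)/\Diff(M,\Sigma)$ and began the study of
its homotopy type. We write $\HH^\circ(M,\Sigma)$ for the path component
consisting of the surfaces isotopic to $\Sigma$. For hyperbolic $M$, they
showed that it is a classifying space for the \textit{Goeritz group}
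$G(M,\Sigma)$, the kernel of $\Mod(M,\Sigma)\to\Mod(M)$, and that it is
contractible when $\Sigma$ has Hempel distance at least~$4$.

This leaves the question of which homotopy types occur. The Goeritz groups
that have been studied belong to special families, such as reducible
splittings of genus $2$~\cite{CK} and splittings induced by open
books~\cite{Jopen,JR}. Our main result shows that in general these spaces
carry the homology of arbitrary finite complexes. It is in the spirit of the
theorem of D.~Kan and W.~Thurston~\cite{KT}, with a split surjection in place
of an isomorphism.

\begin{maintheorem}\label{thm:universal}
Let $K$ be a finite connected CW-complex. There are a closed orientable
hyperbolic $3$-manifold $M$, a Heegaard surface $\Sigma$ in $M$, and a map
\[\HH^\circ(M,\Sigma)\to K\]
that is surjective on fundamental groups and, for every local coefficient
system on $K$, is split surjective on homology and split injective on
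cohomology.
\end{maintheorem}

\begin{maincorollary}\label{coro:homology}
The cohomology ring of any finite connected complex is a subring, and an
additive direct summand, of the cohomology ring of the Goeritz group of a
Heegaard splitting of a closed hyperbolic $3$-manifold. For any finitely
generated abelian groups $A_1,\ldots,A_n$, there is such a Goeritz group $G$
with $A_i$ a direct summand of $H_i(G;\mathbb Z)$ for each~$i$.
\end{maincorollary}

Theorem~\ref{thm:universal} will be deduced from a result about retracts. We
index the cells of the cube $[-1,1]^n$ by their centers
$\xi\in\{-1,0,1\}^n$. Given a subcomplex $X$ of the cube, call two distinct
indices $a$ and $b$ \textit{independent} if $\xi_a=\xi_b=0$ for some cell
$\xi$ of $X$. We say that $X$ is \textit{quadratic} if its cells are exactly
the zeros of a function $E\colon\{-1,0,1\}^n\to\mathbb Z_{\geq0}$ which is a
sum of integer-valued functions, each depending either on one coordinate or
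on two coordinates that are not independent.

\begin{maintheorem}\label{thm:retract}
Let $X_0$ be a component of a quadratic complex, and let $s\geq0$. There are a
closed orientable hyperbolic $3$-manifold $M$ and a Heegaard surface $\Sigma$
in $M$ such that $X_0$ is a homotopy retract of $\HH^\circ(M,\Sigma')$
whenever $\Sigma'$ is obtained from $\Sigma$ by at most $s$ stabilizations.
\end{maintheorem}

\begin{maincorollary}\label{coro:coxeter}
The commutator subgroup of any finitely generated right-angled Coxeter group
is a retract of the Goeritz group of a Heegaard splitting of a closed
hyperbolic $3$-manifold.
\end{maincorollary}

The path components of the spaces of Heegaard splittings are also
unrestricted. The isotopy classes of Heegaard surfaces in $M$ are the vertices
of a tree whose edges are stabilizations (see~\cite{CGK}). The
\textit{stable genus} of two surfaces is the least genus of a common
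stabilization. Pairs requiring many stabilizations were found by J.~Hass,
A.~Thompson, and W.~Thurston~\cite{HTT} for oriented surfaces, and by
D.~Bachman~\cite{Bachman} and Johnson~\cite{Jstable} for unoriented ones. The
hypotheses of our last theorem say exactly that the $d_{ii}$ are the heights
of the leaves of a finite rooted tree, and that the paths from leaves $i$ and
$j$ to the root meet at height~$d_{ij}$.

\begin{maintheorem}\label{thm:trees}
Let $(d_{ij})$ be a symmetric integer matrix of size $n\geq2$, with
$d_{ij}>d_{ii}$ for $i\neq j$ and $d_{il}\leq\max(d_{ij},d_{jl})$ for all
$i,j,l$. There are an integer $c$ and a closed orientable hyperbolic
$3$-manifold with unstabilized Heegaard surfaces $\Sigma_1,\ldots,\Sigma_n$
such that $\Sigma_i$ has genus $c+d_{ii}$, and the stable genus of $\Sigma_i$
and $\Sigma_j$ is $c+d_{ij}$.
\end{maintheorem}

We remark that in Theorems~\ref{thm:universal} and~\ref{thm:retract} the
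manifold depends on the complex and the splittings are stabilized. We do not
determine the whole Goeritz group, and the method says nothing about a fixed
manifold such as $S^3$.

The manifolds are built from blocks having Heegaard splittings of large
distance. A sweepout of bounded genus must cross each block in at least one of
two directions. This is Johnson's notion of spanning~\cite{Jstable}, and it is
the closest antecedent of our method. The use of such directions to encode
Boolean conditions is due to Bachman, R.~Derby-Talbot, and
E.~Sedgwick~\cite{BDS}. Here the directions define a map from the space of
Heegaard splittings to a cube. A homological inequality confines its image to
$X$, and isotopies with disjoint supports provide a section, much as commuting
moves define the state complexes of A.~Abrams and R.~Ghrist~\cite{AG}. The
passage to arbitrary finite complexes uses hyperbolization, in the form given
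by M.~Davis and T.~Januszkiewicz~\cite{DJ} following M.~Gromov and
R.~Williams.

Sections~\ref{sec:blocks} through~\ref{sec:relative} develop the tools.
Section~\ref{sec:retract} contains the proofs of Theorem~\ref{thm:retract} and
Corollary~\ref{coro:coxeter}, Section~\ref{sec:finite} those of
Theorem~\ref{thm:universal} and Corollary~\ref{coro:homology}, and
Section~\ref{sec:trees} that of Theorem~\ref{thm:trees}.

\section{Blocks, signs, and amalgamations}
\label{sec:blocks}

All manifolds are orientable. A \textit{block} is a compact $3$-manifold with
a Heegaard splitting $M_v=C_v^-\cup_{H_v}C_v^+$, such that neither
\textit{half} $C_v^\pm$ is a product and every boundary component has genus at
least $2$. Its \textit{distance} is the distance in the curve complex of $H_v$
between the sets of meridians of the two halves. A block with prescribed
halves can be given arbitrarily large distance: start from a closed splitting
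of large distance~\cite{Hempel} and delete neighborhoods of suitable subgraphs
of spines, which only shrinks the sets of meridians.

An \textit{assembly} is a closed connected $3$-manifold $M$ formed from two or
more blocks by joining their boundary components in pairs with products
$F_e\times I$, called \textit{edges}. The two ends of an edge are always on
different blocks. Blocks and edges are the \textit{pieces} of~$M$.

\begin{lemma}\label{lem:hyperbolic}
If all blocks have distance at least $3$, then $M$ is hyperbolic and the
surfaces $F_e$ are incompressible.
\end{lemma}

\begin{proof}
The blocks are irreducible with incompressible boundary~\cite{CG}, and contain
no essential annuli or tori~\cite{Sprox}. So $M$ is Haken, contains no
incompressible torus, and is not Seifert-fibered. Thurston's hyperbolization
theorem applies.
\end{proof}

A \textit{sign vector} $\sigma$ assigns a sign $\sigma_v$ to each block. The
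half $C_v^{\sigma_v}$ is then called \textit{upper}, and the other half
\textit{lower}. We think of a flow crossing each block from its lower to its
upper half. An end of an edge is \textit{incoming} if it lies on a lower half
and \textit{outgoing} if it lies on an upper half. An edge is
\textit{coherent} if it has one end of each kind. An incoherent edge is a
\textit{source} if both ends are incoming and a \textit{sink} if both are
outgoing. Put
\begin{equation}\label{eq:genus}
\begin{gathered}
g(\sigma)=g_0+\sum_{e\text{ incoherent}}\genus(F_e)\ ,\quad\text{where}\\
g_0=1+\sum_v(\genus(H_v)-1)-\sum_e(\genus(F_e)-1)\ .
\end{gathered}
\end{equation}

Given $\sigma$, the boundary of any union $N$ of pieces is divided into
$\partial_-N$, where the flow enters, and $\partial_+N$, where it leaves. Each
piece $N$ has a Heegaard splitting $(V,W)$ with $\partial_-N\subset V$ and
$\partial_+N\subset W$. For a block we use $H_v$, and for a coherent edge a
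level surface. For an incoherent edge we use two level surfaces joined by a
vertical tube.

Call $\sigma$ \textit{acyclic} on a connected union of pieces $N$ if the
coherent edges in $N$ form no directed cycle. In that case the splittings of
the pieces can be amalgamated~\cite{Schultens} to a splitting $S(\sigma,N)$ of
$N$. Its lower side is built from $\partial_-N$ by extending the $0$- and
$1$-handles of the lower sides of the pieces downward through product regions.
Amalgamation is well defined up to isotopy and may be performed in any order
\cite[Proposition~3.1]{Lackenby}, so it commutes with stabilization. Counting
Euler characteristics shows that $S(\sigma)=S(\sigma,M)$ has
genus~$g(\sigma)$.

Let $g(\sigma;v)$ be the number obtained from~\eqref{eq:genus} by regarding
all the ends on $M_v$ as outgoing, and adding $\genus(H_v)$. It does not
depend on $\sigma_v$.

\begin{lemma}\label{lem:flip}
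Let $N$ contain $M_v$ and all edges that meet it, and suppose that neither
half of $M_v$ is a handlebody. Let $\sigma$ and $\sigma'$ be acyclic on $N$ and
differ only at $v$. Then $S(\sigma,N)$ stabilized $g(\sigma;v)-g(\sigma)$
times is isotopic to $S(\sigma',N)$ stabilized $g(\sigma;v)-g(\sigma')$ times.
\end{lemma}

\begin{proof}
Insert a source $H_v\times I$ between the halves of $M_v$, and regard both
halves as upper. Amalgamation gives a splitting $S^*$ of $N$ of the required
genus. By symmetry, it suffices to show that $S^*$ is a stabilization of
$S(\sigma,N)$.

Let $C$ be the lower half of $M_v$ for $\sigma$. Amalgamating the new source
with $C$ gives the splitting of $C$ whose lower side is a neighborhood of a
spine of a parallel copy of $H_v$. This spine can be chosen to consist of
spines of the surfaces $F_e\subset\partial C$, cores of the $1$-handles of $C$,
and meridians of those $1$-handles that lie outside a maximal tree. The
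meridians bound disjoint disks, so they are stabilizations. Deleting them
leaves the amalgamation of a source at each $F_e$ with $C$, now regarded as a
lower half.

Consider an edge $e$ meeting $C$. If it is coherent for $S^*$, then together
with the new source at $F_e$ it forms a source, as it should for $\sigma$. If
it is a sink for $S^*$, then it is coherent for $\sigma$. In that case the
sink and the new source amalgamate to a splitting of $F_e\times I$ separating
the two ends, and every such splitting is a stabilization of a level
surface~\cite{ST}.
\end{proof}

\section{Collars and valid signs}
\label{sec:collars}

Fix sweepouts $f_v\colon M_v\to[-1,1]$. Thus $f_v^{-1}(\pm1)$ is the union of
$\partial M_v\cap C_v^\pm$ and a graph whose edges are dual to meridian disks,
and the other level sets, called \textit{slices}, are parallel to $H_v$. By a
\textit{spine} of a closed surface we mean a graph whose complement is an open
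disk.

Let $\HH_r^+$ be the space of cooriented Heegaard surfaces of genus $r\geq2$ in
$M$. A \textit{collar} of such a surface $R$ is an embedding of
$R\times[-1,1]$ in $M$ that is the inclusion on $R\times\{0\}$ and respects
the coorientation. The image $R_t$ of $R\times\{t\}$ bounds handlebodies $V_t$
below and $W_t$ above. The collar is \textit{full} if each of $V_{-1}$ and
$W_1$ misses a spine of some slice in every block. Let $\FF_r$ be the space of
surfaces in $\HH_r^+$ equipped with full collars.

\begin{lemma}\label{lem:full}
Every map from a finite complex to $\HH_r^+$ lifts to $\FF_r$, and
$\FF_r\to\HH_r^+$ is a weak homotopy equivalence.
\end{lemma}

\begin{proof}
The space of surfaces with arbitrary collars fibers over $\HH_r^+$ (see
\cite[Section~2]{JM}), and the fibers are contractible by uniqueness of
collars. So it suffices to deform any family of collars over a finite complex
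into a family of full ones, without moving the middle surfaces, and keeping
full collars full. We do this by lengthening the collars. Since this only
shrinks $V_{-1}$ and $W_1$, it preserves fullness, and we may treat the
simplices of the parameter complex one at a time.

Near a simplex of dimension $d$, choose a continuous family of graphs that are
spines of the handlebodies $V_{-1}$. In each block, fix spines of $d+1$
different slices. Meeting one of these is a condition of codimension $1$, so
after a perturbation each member of the family over the simplex misses at
least one of them in each block. Lengthen the collars until $V_{-1}$ is a very
small neighborhood of its spine, tapering the deformation off outside the
simplex. Do the same for $W_1$.
\end{proof}

We say that the sign $+$ is \textit{valid} at $v$ for a collar if there are a
level $t$, spines $\Theta^-$ and $\Theta^+$ of $H_v$, and an embedding
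$j\colon H_v\times[0,1]\to\Int M_v$, isotopic in $M_v$ to a product
neighborhood of $H_v$ running from $C_v^-$ to $C_v^+$, such that
\[ j(\Theta^-\times\{0\})\subset\Int V_t\qquad\text{and}\qquad
j(\Theta^+\times\{1\})\subset\Int W_t\ .\]
Validity of $-$ is defined with the halves interchanged. This is the spanning
condition of~\cite{Jstable}, relaxed by allowing an isotopy of the block.
Validity is an open condition, both signs may be valid, and reversing the
coorientation reverses the valid signs. A sign vector is valid if each of its
entries is.

The next lemma is a variant of the distance bounds
in~\cite{BS,Jstable,STo}. We make no effort to optimize the constant.

\begin{lemma}\label{lem:span}
If all blocks have distance greater than $8r+30$, then every element of
$\FF_r$ has a valid sign vector.
\end{lemma}

\begin{proof}
Fix a block, and write $f=f_v$ and $H=H_v$. After a small isotopy of $f$, the
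collar is still full and is in general position with respect to $f$
\cite{RS,KS}. That is, no $R_t$ contains an edge of the two graphs, and each
slice has at most one tangency with $R_t$, which is nondegenerate, apart from
at most one exceptional slice for each $t$. That slice has either a birth-death
tangency or two nondegenerate ones.

We claim that each $R_t$ misses a spine of some slice. Granting this, consider
the set of $t$ for which a spine of a slice lies in $\Int V_t$, and the set for
which one lies in $\Int W_t$. These are open, nonempty by fullness, and cover
$[-1,1]$, so they meet. Two spines of one slice always intersect, so we obtain
two different slices, and hence a valid sign.

Suppose that the claim fails for $R=R_t$. Then for every regular value $x$, the
set $A_x$ of isotopy classes of essential curves of $R\cap f^{-1}(x)$ in the
slice is nonempty. We regard $A_x$ as a simplex in the curve complex of $H$.
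The curves just below a critical level can be made disjoint from those just
above it. The one exception is a level with two saddles, where they intersect
at most $4$ times and so are at distance at most~$5$.

Call $x$ negative or positive if $A_x$ comes within distance $1$ of the
meridians of $C_v^-$ or $C_v^+$ respectively. Values near $-1$ are negative and
values near $1$ are positive, since $R$ misses a point on an edge of each
graph. Suppose that a curve essential in $f^{-1}(x)$ bounds a disk in $R$. An
innermost such disk can be surgered off the slice and off the incompressible
surface $\partial M_v$, so $A_x$ contains a meridian. Since the distance is
large, there is therefore an interval $[x_0,x_1]$, beginning just after a
negative interval of regular values and ending just before a positive one, over
which every level curve that is essential in $H$ is essential in $R$.

Consider the Reeb graph of $f|_R$ over a subinterval $[y_0,y_1]$ that avoids
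the exceptional level. Of the three curves at a saddle, either none is
essential in $H$, or exactly two are and they are isotopic, or all three are.
Saddles of the last kind give disjoint essential pairs of pants in $R$, so
there are at most $2r-2$ of them. Cutting at these saddles divides the essential
part of the Reeb graph into arcs and circles, on each of which the isotopy
class is constant. There are at most $r$ circles, and at most $3r-3$ arcs that
do not reach $y_0$ or $y_1$. So at most $4r$ classes occur besides those in
$A_{y_0}\cup A_{y_1}$. Consequently any element of $A_{y_0}$ is within $4r+3$
of any element of $A_{y_1}$.

Applying this on both sides of the exceptional level bounds the distance of the
block by $6+(4r+3)+5+(4r+3)+6$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:standard}
If $\sigma$ is acyclic on $M$, then $S(\sigma)$ has a full collar for which
$\sigma$ is valid. If a Heegaard surface has a full collar for which a sign
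vector is valid, then so does its stabilization.
\end{lemma}

\begin{proof}
Realize the splittings of the pieces by a Morse function with a generic
gradient, having each $H_v$ in a regular level. The descending manifolds of the
critical points of index $0$ and $1$ form a spine for one side of $S(\sigma)$,
and the ascending manifolds of those of index $2$ and $3$ form a spine for the
other. Lower the function in a thin neighborhood of the first graph and raise
it in a thin neighborhood of the second, until all levels in the original range
are regular. These levels form a collar. The two neighborhoods miss spines of
slices on both sides of each $H_v$, so $\sigma$ is valid. Lengthening the
collar makes it full and preserves validity.

For the second statement, choose a vertical arc of the collar that misses the
finitely many spines exhibiting validity. In a thin neighborhood of a slight
extension of this arc, give the collar coordinate a canceling pair of critical
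points of index $1$ and $2$. Then lower the first below $-1$, raise the second
above $1$, and lengthen.
\end{proof}

\section{The genus inequality}
\label{sec:inequality}

Different blocks may be crossed at different levels of a collar. Nonetheless,
their contributions to the genus add. In this section, homology has rational
coefficients.

\begin{theorem}\label{thm:inequality}
If $\sigma$ is valid for a collar of a Heegaard surface of genus $r$, then
$g(\sigma)\leq r$.
\end{theorem}

\begin{proof}
Let $j_v$ and $t_v$ exhibit the validity of $\sigma_v$, and denote the two
spines by $\Theta_v^-\subset\Int V_{t_v}$ and $\Theta_v^+\subset\Int W_{t_v}$.
Put $S_v=j_v(H_v\times\{1\})$, and let $D_v$ be the open disk
$S_v-\Theta_v^+$. Cut $M$ along all the $S_v$ to obtain $Y$. Let $\partial_+Y$
consist of the copies of the $S_v$ that face the $\Theta_v^-$, and let
$\partial_-Y$ consist of the other copies. Write
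$\beta_i=\dim H_i(Y,\partial_-Y)$. We first show that
\begin{equation}\label{eq:betti}
\beta_1-\beta_0=g(\sigma)-1\ .
\end{equation}

Build $Y$ from $\partial_-Y$ by adding the upper halves, then the edges, then
the lower halves. Write $h_e=\genus(F_e)$. The upper halves contribute only
$2$- and $3$-handles. A source contributes a $0$-handle, $2h_e$ $1$-handles,
and a $2$-handle. A sink contributes a $1$-handle, $2h_e$ $2$-handles, and a
$3$-handle. The lower half of $M_v$ contributes only $0$- and $1$-handles, with
the $1$-handles in excess by $\genus(H_v)-1-\sum(h_e-1)$, summed over its ends.
Every $2$-handle runs algebraically zero times over every $1$-handle. So
$\beta_1-\beta_0$ is the total excess of $1$-handles over $0$-handles. A
coherent edge has one incoming end, a source has two, and a sink has none.
The excess is therefore
\[ g_0-1+\sum_{\text{sources}}\big((2h_e-1)-(h_e-1)\big)
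+\sum_{\text{sinks}}\big(1+(h_e-1)\big)\ ,\]
which proves~\eqref{eq:betti}.

Let $p$ be the number of blocks, let $D\subset\partial_+Y$ be the union of the
copies of the $D_v$, and put $Q=H_1(Y,\partial_-Y\cup D)$. Every component of
$Y$ meets $\partial_-Y\cup D$, so the exact sequence of the triple gives
$\dim Q=g(\sigma)-1+p$. It remains to show that $\dim Q\leq r+p-1$.

Any $1$-chain in $M$ that is in general position, misses the $\Theta_v^+$, and
has boundary in $\bigcup D_v$, determines a class in $Q$. Let $\Gamma$ be a
spine of $V_{-1}$, and note that it misses the $\Theta_v^+$. Let $Q'\subset Q$
be spanned by the classes of the cycles of $\Gamma$ and of $p-1$ arcs joining
one of the disks $D_v$ to the others. Then $\dim Q'\leq r+p-1$, and we will
show that $Q'=Q$.

Let $I_v\subset Q$ be the image of $H_1(S_v)\cong H_1(S_v,D_v)$, using the copy
of $S_v$ in $\partial_+Y$. Suppose that $z$ is a $1$-cycle missing the
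$\Theta_v^+$, that $\gamma$ is a cycle in $\Gamma$, and that
$z-\gamma=\partial c$ for a $2$-chain $c$ in general position. Cutting $c$
along the $S_u$ gives
\begin{equation}\label{eq:cut}
[z]\in Q'+\sum I_u\ ,\quad
\text{summed over those $u$ for which $c$ meets $\Theta_u^+$.}
\end{equation}
Indeed, the part of the boundary of the cut chain lying in $\partial_-Y$
vanishes in $Q$. The part lying in the copy of $S_u$ in $\partial_+Y$ is
contained in $D$ unless $c$ meets $\Theta_u^+$.

Any class in $Q$ has a representative with boundary in the disks, obtained by
sliding endpoints in $\partial_-Y$. After adding multiples of the chosen arcs,
it closes up to a cycle of $M$. Since $H_1(\Gamma)\to H_1(M)$ is surjective,
\eqref{eq:cut} shows that $Q=Q'+\sum_vI_v$.

Now any class in $I_v$ is represented by a cycle $z$ in $\Theta_v^-$, and $z$
is homologous to a cycle of $\Gamma$ within the handlebody $V_{t_v}$. This
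handlebody misses $\Theta_u^+$ whenever $t_u\geq t_v$. So \eqref{eq:cut} gives
$I_v\subset Q'+\sum_{t_u<t_v}I_u$. By induction on the order of the $t_v$,
every $I_v$ lies in~$Q'$.
\end{proof}

\section{Amalgamation piece by piece}
\label{sec:relative}

To construct families of Heegaard surfaces, we need representatives of
amalgamations whose intersection with each piece depends only on local data.

Fix a disk $D_F$ in each boundary component $F$ of each block, and label each
$F$ by one of the letters $V$ and $W$. Let $\sigma$ be acyclic on $M$. The
labeling is \textit{admissible} if no piece has both a component of
$\partial_-$ labeled $W$ and a component of $\partial_+$ labeled $V$.

Let $(V,W)$ be the splitting of a piece, possibly stabilized. For a component
$F$ of $\partial_+$, the compression body $W$ contains a product $F\times I$ to
which $1$-handles are attached. If $F$ is labeled $W$, move their feet off
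$D_F$ and transfer the tube $D_F\times I$ from $W$ to $V$. If $F$ is labeled
$V$, slide their feet into $D_F$ and transfer $\overline{F-D_F}\times I$ from
$W$ to $V$. Treat the components of $\partial_-$ in the same way, with the
roles of $V$ and $W$ reversed. By admissibility, the transfers in one of the
two directions involve only tubes. Their ends can be moved along the Heegaard
surface to avoid the transfers in the other direction.

Afterward $F-D_F$ belongs to the side named by its label, and $D_F$ to the other
side, so the surfaces in adjacent pieces fit together. In each piece, $V$ is
obtained from a collar of $V\cap\partial_-$ by attaching the same $0$- and
$1$-handles as before, and dually for $W$. The union is thus formed by
extending these handles through product regions. That is, it represents the
amalgamation. We call it a \textit{piecewise amalgamation}.

\begin{lemma}\label{lem:support}
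Let $N$ be a connected union of pieces, with $\partial_-N$ labeled $V$ and
$\partial_+N$ labeled $W$. Suppose that the data of two piecewise amalgamations
agree outside $\Int N$, and that the two amalgamated splittings of $N$ are
isotopic. Then an ambient isotopy supported in $\Int N$ carries one piecewise
amalgamation to the other.
\end{lemma}

\begin{proof}
With these labels, the part of either surface in $N$ is obtained from the
amalgamated splitting of $N$ by tubing along one vertical arc to each component
of $\partial N$. By hypothesis, we may assume that the two splittings of $N$
coincide.

In a compression body, a system of vertical arcs, one ending at a given point
of each negative boundary component, is unique up to isotopy fixing the
negative boundary. For any two spines differ by edge slides, and the slides can
be made to avoid the arcs (compare \cite[Section~2]{Shaken}). Apply this on one
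side of the splitting and then on the other. By general position, the endpoints
of the moving arcs avoid those of the arcs on the opposite side. These isotopies
extend to ambient ones that preserve the splitting, and uniqueness of regular
neighborhoods then matches the tubes.
\end{proof}

\section{Quadratic complexes as retracts}
\label{sec:retract}

\begin{retracttheorem}
Let $X_0$ be a component of a quadratic complex, and let $s\geq0$. There are a
closed orientable hyperbolic $3$-manifold $M$ and a Heegaard surface $\Sigma$
in $M$ such that $X_0$ is a homotopy retract of $\HH^\circ(M,\Sigma')$
whenever $\Sigma'$ is obtained from $\Sigma$ by at most $s$ stabilizations.
\end{retracttheorem}

We begin by constructing $M$. Let the quadratic complex $X\subset[-1,1]^n$ be
defined by $E$, and let $\ell_a^\pm(\xi)$ be $1$ if $\xi_a=\pm1$ and $0$
otherwise. Then $E$ is an integer combination of $1$, the functions
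$\ell_a^\pm$, and the products of one of $\ell_a^+,\ell_a^-$ with one of
$\ell_b^+,\ell_b^-$, for $a\neq b$ not independent. For such a pair, the
nonnegative function
\[(1-\ell_a^+-\ell_a^-)(1-\ell_b^+-\ell_b^-)\]
vanishes on the cells of $X$. Adding multiples of these functions, we may assume
that all the products have nonnegative coefficients in $E$. Up to an additive
constant, $2E$ is then a sum of \textit{terms} of the three forms
\[ 1-\ell-\ell'+2\ell\ell'\ ,\qquad \ell\ ,\qquad 1-\ell\ ,\]
with repetitions allowed. Here $\ell$ and $\ell'$ are among the $\ell_a^\pm$,
and in the first form they belong to distinct indices that are not independent.
The first form equals $1$ when $\ell=\ell'$ and $0$ otherwise.

Let $m$ be the number of terms. Put $q=n(2m+1)+s$, and choose integers $k$ and
$w\geq2$ with
\[4k>q\qquad\text{and}\qquad 2w>2mk+q\ .\]
The assembly $M$ has the following pieces.
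\begin{enumerate}
\item There are two blocks $M_A$ and $M_Z$, and an \textit{anchor} edge of genus
$2w$ joining $C_A^+$ to $C_Z^-$.
\item For each index $a$ there is a \textit{wire}, consisting of blocks
$M_{a,j}$ of Heegaard surface genus $w+2m+1$, for $-k\leq j\leq k$, and edges of
genus $w$. These join $C_{a,j}^+$ to $C_{a,j+1}^-$, and join both $C_{a,-k}^-$
and $C_{a,k}^+$ to $C_Z^-$. We call $M_{a,0}$ the \textit{central} block.
\item For $1\leq i\leq k$, let the \textit{inner} halves $C_{a,-i}^+$ and
$C_{a,i}^-$ represent $\ell_a^+$ and $\ell_a^-$ respectively. For each term and
each $i$ there is a \textit{coupling} edge of genus $2$. For a term of the first
form, it joins the halves representing $\ell$ and $\ell'$. For a term of the
second or third form, it joins the half representing $\ell$ to $C_A^+$ or to
$C_Z^-$ respectively.
\end{enumerate}
The genera of $H_A$ and $H_Z$ are any numbers large enough to accommodate their
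edges. The distances will be chosen shortly.

Both ends of a wire are attached to the same half of $M_Z$, so for every sign
vector each wire has an odd number of incoherent edges. Call $\sigma$
\textit{regular} if $\sigma_A=\sigma_Z=+$ and each wire has exactly one. That
edge is then a source, with signs $-$ before it and $+$ after it. For regular
$\sigma$ and $1\leq i\leq k$, define a cell $\xi^i(\sigma)$ of the cube by
\[\xi^i_a=(\sigma_{a,-i}+\sigma_{a,i})/2\ .\]
Each $\xi^i$ is a face of $\xi^{i+1}$. The $i$th half representing $\ell$ is
upper exactly when $\ell(\xi^i)=1$, so a coupling edge is incoherent exactly
when its term equals $1$ at $\xi^i$. Hence there is a constant
$g_1\leq g_0+nw+2mk$ such that
\begin{equation}\label{eq:energy}
g(\sigma)=g_1+4\sum_{i=1}^kE(\xi^i(\sigma))
\end{equation}
for all regular $\sigma$. We give every block distance greater than
$8(g_1+q)+30$. By Lemma~\ref{lem:hyperbolic}, $M$ is hyperbolic.

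\begin{lemma}\label{lem:confine}
If $g(\sigma)\leq g_1+q$, then $\sigma_A=\sigma_Z$. If this common sign is $+$,
then $\sigma$ is regular and $\xi^1(\sigma)$ is a cell of $X$.
\end{lemma}

\begin{proof}
An incoherent anchor, or a wire with three or more incoherent edges, would give
$g(\sigma)\geq g_0+nw+2w>g_1+q$. If $\xi^1$ is not a cell of the subcomplex $X$,
then no $\xi^i$ is, and \eqref{eq:energy} gives
$g(\sigma)\geq g_1+4k>g_1+q$.
\end{proof}

Fix $r$ with $g_1+q-s\leq r\leq g_1+q$. For a vertex $\epsilon$ of $X$, let
$\sigma^\epsilon$ be the regular sign vector that equals $\epsilon_a$ on all
blocks of wire $a$.

\begin{proposition}\label{prop:section}
There is a continuous map $z\mapsto\Sigma_z$ from $X$ to $\HH_r^+$ with the
following properties.
\begin{enumerate}
\item For each vertex $\epsilon$, $\Sigma_\epsilon$ is a stabilization of
$S(\sigma^\epsilon)$.
\item If $z_a=\pm1$, then the sign $z_a$ is valid at the central block of wire
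$a$ for every collar of $\Sigma_z$.
\end{enumerate}
\end{proposition}

\begin{proof}
For a vertex $\epsilon$, call a noncentral wire block \textit{low} if its inner
half is upper and \textit{high} otherwise. Also call $M_A$ low and $M_Z$ high.
Every coherent edge goes forward in the following order: $M_A$, the low wire
blocks by decreasing $|j|$, the central blocks, the high wire blocks by
increasing $|j|$, and $M_Z$. So $\sigma^\epsilon$ is acyclic.

Give the label $V$ to the boundary components of low blocks and of lower halves
of central blocks, and the label $W$ to all others. This is admissible, since a
coherent edge whose outgoing end is labeled $W$ is a wire edge leading to a high
block. Stabilize $2m+1$ times in a small ball in each central block, and
$r-g_1-n(2m+1)$ times in $M_Z$. Let $\Sigma_\epsilon$ be the piecewise
amalgamation, where in each piece we make one fixed choice for each possible set
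of signs and labels. By~\eqref{eq:energy}, $\Sigma_\epsilon$ has genus $r$.

Let $N_a$ be the union of the blocks of wire $a$ and all edges meeting them. Its
boundary lies on other blocks. Outgoing ends there are on low blocks and
incoming ends are on high blocks, so $\partial_-N_a$ is labeled $V$ and
$\partial_+N_a$ is labeled $W$.

Suppose that $\epsilon$ and $\epsilon'$ are the endpoints of an edge of $X$,
with $\epsilon_a=-1$ and $\epsilon'_a=1$. Then $\Sigma_\epsilon$ and
$\Sigma_{\epsilon'}$ agree outside $N_a$. We can pass from $\sigma^\epsilon$ to
$\sigma^{\epsilon'}$ by moving the source along wire $a$, one block at a time.
The intermediate sign vectors are regular, and acyclic on $N_a$. For each of
them, every $\xi^i$ is the given edge of $X$ or one of its endpoints, so
$g(\sigma)=g_1$.

Suppose that a step changes the sign at $v$. Regarding all ends on $M_v$ as
outgoing makes all edges of wire $a$ coherent, and leaves the coupling edges as
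they are either just before or just after the step. Therefore
\[g(\sigma;v)=g_1-w+\genus(H_v)=g_1+2m+1\ .\]
By Lemma~\ref{lem:flip}, $S(\sigma^\epsilon,N_a)$ and
$S(\sigma^{\epsilon'},N_a)$ are isotopic after $2m+1$ stabilizations. By
Lemma~\ref{lem:support}, there is an ambient isotopy $\psi_a(x)$,
$-1\leq x\leq1$, supported in $\Int N_a$, that carries $\Sigma_\epsilon$ to
$\Sigma_{\epsilon'}$. The parts of these two surfaces in $N_a$ are determined by
the $\epsilon_b$ with $b$ not independent of $a$. We choose $\psi_a$ to depend
only on those signs.

If $a$ and $b$ are independent, then no coupling edge joins their wires, so
$N_a$ and $N_b$ are disjoint. For a cell of $X$ with set of free coordinates
$J$, let $\epsilon$ be its vertex with $\epsilon_a=-1$ for all $a\in J$. For $z$
in this cell, put
\[\Sigma_z=\Big(\prod_{a\in J}\psi_a(z_a)\Big)(\Sigma_\epsilon)\ .\]
The factors have disjoint supports, and the choice of each is unaffected by the
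other coordinates in $J$. So these definitions agree on common faces.

Finally, if $z_a=\pm1$, then in the central block of wire $a$, $\Sigma_z$
consists of $H_{a,0}$ with two thin tubes and some small handles, cooriented
according to $z_a$. Nearby slices on its two sides have spines missing the tubes
and handles. So $z_a$ is valid, with $t=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:retract}]
By Lemma~\ref{lem:full}, the family $\Sigma_z$, $z\in X_0$, lifts to a map
$\iota$ from $X_0$ to a path component $\FF$ of $\FF_r$. Put
$\Sigma'=\Sigma_\epsilon$ for a fixed vertex $\epsilon$ of $X_0$. As $r$ varies,
these surfaces are the first $s$ stabilizations of the one of least genus,
together with that surface, which we take to be $\Sigma$.

By Lemma~\ref{lem:span}, every point of $\FF_r$ has a valid sign vector. By
Theorem~\ref{thm:inequality} and Lemma~\ref{lem:confine}, every valid sign
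vector has $\sigma_A=\sigma_Z$. So exactly one sign is valid at $M_Z$, and it is
locally constant. By Lemma~\ref{lem:standard}, it is $+$ on $\FF$. In
particular, no isotopy reverses the coorientation of $\Sigma'$, and
Lemma~\ref{lem:full} shows that $\FF\to\HH^\circ(M,\Sigma')$ is a weak homotopy
equivalence. Since $\HH^\circ(M,\Sigma')$ has the homotopy type of a
CW-complex~\cite{JM}, it suffices to find a left homotopy inverse for $\iota$.

Say that $y\in[-1,1]^n$ is \textit{compatible} with a point of $\FF$ if $y_a=1$
whenever $+$ is the only valid sign at the central block of wire $a$, and
$y_a=-1$ whenever $-$ is the only one. The compatible points form a convex set.
We claim that they lie in $X$. Fix a valid $\sigma$. By
Lemma~\ref{lem:confine}, $\xi=\xi^1(\sigma)$ is a cell of $X$. If $\xi_a=\pm1$,
then both neighbors of the central block have sign $\xi_a$. Since all valid sign
vectors are regular, $\xi_a$ is the only valid sign at the central block, so
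$y_a=\xi_a$. Thus $y$ lies in the closed cell $\xi$, proving the claim.

The space $\FF$ is metrizable, and the sets on which only $+$ or only $-$ is
valid at a given block are closed and disjoint. So Urysohn's lemma gives a
continuous choice of compatible points, which is a map $\rho\colon\FF\to X$. By
Proposition~\ref{prop:section}(2), it also gives a map $\rho'\colon X_0\to X$
such that $\rho'(z)$ is compatible with $\iota(z)$, and $\rho'(z)_a=z_a$
whenever $z_a=\pm1$. The linear homotopy from $\rho\circ\iota$ to $\rho'$
passes through compatible points, so it stays in $X$. Since $\rho'$ takes each
closed cell into itself, it is homotopic to the inclusion of $X_0$. Therefore
$\rho$ maps $\FF$ into $X_0$, and $\rho\circ\iota$ is homotopic to the identity.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro:coxeter}]
Index the coordinates by the standard generators of the Coxeter group. Let
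$E(\xi)$ be the number of noncommuting pairs $\{a,b\}$ with $\xi_a=\xi_b=0$.
This defines a connected quadratic complex, the real moment-angle complex, whose
fundamental group is the commutator subgroup \cite[Section~1.2]{Davis}. Apply
Theorem~\ref{thm:retract} and \cite[Corollary~1]{JM}.
\end{proof}

\section{Arbitrary finite complexes}
\label{sec:finite}

\begin{universaltheorem}
Let $K$ be a finite connected CW-complex. There are a closed orientable
hyperbolic $3$-manifold $M$, a Heegaard surface $\Sigma$ in $M$, and a map
$\HH^\circ(M,\Sigma)\to K$ that is surjective on fundamental groups and, for
every local coefficient system on $K$, is split surjective on homology and split
injective on cohomology.
\end{universaltheorem}

\begin{proof}
Replace $K$ by a homotopy equivalent simplicial complex in which every simplex
is a face of a $d$-simplex, for some $d\geq2$, and then by its barycentric
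subdivision. Now $K$ is a flag complex, and its vertices are colored by
$0,\ldots,d$ so that adjacent vertices have different colors.

Let $L$ be the antiprism subdivision of the boundary of the $d$-simplex
\cite{IJ,ABJ}. Its vertices are the pairs $(i,S)$ with
$i\in S\subsetneq\{0,\ldots,d\}$. Distinct vertices $(i,S)$ and $(j,T)$ with
$|S|\leq|T|$ are adjacent when $S=T$, or when $S\subset T$ and $j\notin S$, and
$L$ is the flag complex on this graph. It is a triangulated $(d-1)$-sphere, in
which $(i,S)$ lies in the interior of the face $S$. Give $(i,S)$ the color $i$.
Adjacent vertices have different colors. The resulting simplicial map to the
boundary of the $d$-simplex carries each face into itself, so it has degree~$1$.

For $\Lambda$ equal to $K$ or $L$, let $C(\Lambda)$ be the set of functions $y$
from the vertices of $\Lambda$ to $[0,1]$ whose support is empty or spans a
simplex. At most one coordinate of each color is nonzero, and we write $y^i$ for
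the largest coordinate of color $i$. Define
\[X=\{(y,z)\in C(L)\times C(K)\;|\;\max(y^i,z^i)=1\text{ for every }i\}\ .\]
This is a subcomplex of a cube, and we claim that it is quadratic (after
rescaling $[0,1]$ to $[-1,1]$). For a cell of the cube, let $E_1$ count the
nonadjacent pairs of vertices, both in $L$ or both in $K$, for which neither
coordinate is identically $0$. Let $\lambda_i$ and $\kappa_i$ count the vertices
of color $i$, in $L$ and in $K$ respectively, whose coordinates are
identically~$1$. Put
\[E=\nu E_1+\sum_{i=0}^d(1-\lambda_i)(1-\kappa_i)\ .\]
When $E_1=0$, all $\lambda_i$ and $\kappa_i$ are $0$ or $1$. So for a large
integer $\nu$, $E$ is nonnegative and vanishes exactly on the cells of $X$. The
pairs counted by $E_1$ are not independent. Nor are a vertex of $L$ and a vertex
of $K$ of the same color $i$, since if both coordinates were free we would have
$\lambda_i=\kappa_i=0$. This proves the claim.

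Since $L$ has no $d$-simplex, each $y\in C(L)$ has some $y^i=0$. So for
$(y,z)\in X$ we have $\max z^i=1$. The set of such $z$ is identified with $K$ by
radial projection, and we obtain a map $\pi\colon X\to K$, $\pi(y,z)=z$.

Similarly, identify the $d$-simplex $\Delta$ with
$\{u\in[0,1]^{d+1}\;|\;\max u_i=1\}$. The coloring of $K$ defines a map
$K\to\Delta$, $z\mapsto(z^i)$, that embeds each simplex. Define
$\phi\colon C(L)\to\Delta$ by $\phi(y)=(1-y^i)$. As in~\cite{DJ}, form the fiber
product
\[P=\{(y,z)\in C(L)\times K\;|\;z^i=1-y^i\text{ for every }i\}\ .\]
Applying $x\mapsto\min(2x,1)$ to every coordinate maps $P$ into $X$ and preserves
supports. So the composition $P\to X\to K$ is homotopic to the projection
$P\to K$.

We verify that this projection has the properties in the theorem. The space
$C(L)$ is a $d$-ball. Let $\Delta_S$ be the face of $\Delta$ spanned by a
nonempty proper set of colors $S$. Its preimage under $\phi$ is the disjoint
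union of the cells dual to those simplices of $L$ whose set of colors is the
complement of $S$. These cells have dimension $|S|-1$. They inherit orientations
from $C(L)$ and the order of the colors, and the fundamental chains $c_S$ of the
$\phi^{-1}(\Delta_S)$, together with that of $C(L)$, satisfy the same boundary
formula as the faces of $\Delta$. Since $\phi$ is the cone on a map of degree
$1$, each $c_{\{i\}}$ has augmentation~$1$.

The part of $P$ over a closed simplex $\tau$ of $K$ with colors $S$ is a copy of
$\phi^{-1}(\Delta_S)$. Sending $\tau$ to the corresponding copy of $c_S$ defines
a chain map, for any coefficients pulled back from $K$. Its composition with the
projection preserves augmentation and is carried by the closed simplices, so is
chain homotopic to the identity. This gives the splittings on homology and
cohomology. The part of $P$ over each $d$-simplex is a ball, and the part over
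each vertex is nonempty. So $P$ is connected and $\pi_1(P)\to\pi_1(K)$ is
surjective.

Let $X_0$ be the component of $X$ containing the image of $P$. By
Theorem~\ref{thm:retract}, the projection $P\to K$ factors up to homotopy as
\[P\to X_0\to\HH^\circ(M,\Sigma)\to X_0\to K\ ,\]
and the composition of the last two maps is the required one.
\end{proof}

Since $\HH^\circ(M,\Sigma)$ is a classifying space for $G(M,\Sigma)$,
Corollary~\ref{coro:homology} follows. For its second statement, take $K$ to be
a wedge of Moore spaces.

\section{Heegaard trees}
\label{sec:trees}

\begin{treetheorem}
Let $(d_{ij})$ be a symmetric integer matrix of size $n\geq2$, with
$d_{ij}>d_{ii}$ for $i\neq j$ and $d_{il}\leq\max(d_{ij},d_{jl})$ for all
$i,j,l$. There are an integer $c$ and a closed orientable hyperbolic
$3$-manifold with unstabilized Heegaard surfaces $\Sigma_1,\ldots,\Sigma_n$
such that $\Sigma_i$ has genus $c+d_{ii}$, and the stable genus of $\Sigma_i$
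and $\Sigma_j$ is $c+d_{ij}$.
\end{treetheorem}

\begin{proof}
Adding a constant, we may assume that the entries are nonnegative, with maximum
$d$. Ordering the leaves by a planar drawing of the tree, we may also assume that
$d_{ij}=\max_{i\leq l<j}d_{l,l+1}$ for $i<j$. Put $w=d+4$,
$w_{2i-1}=w+d_{ii}$, and $w_{2i}=w+d_{i,i+1}$.

Take $M_A$, $M_Z$, and an anchor of genus $2w$ as in
Section~\ref{sec:retract}, and a single wire with blocks
$M_1,\ldots,M_{2n-2}$. This time the $l$th link of the wire, for
$1\leq l\leq2n-1$, consists of two edges, of genera $2$ and $w_l-2$. The first
link joins $C_Z^-$ to $C_1^-$, the last joins $C_{2n-2}^+$ to $C_Z^-$, and the
others join $C_{l-1}^+$ to $C_l^-$. Let $H_l$ have genus $\max(w_l,w_{l+1})$.
Neither half of $M_l$ is a product, since each meets two edges. Put $c=g_0+w$,
and give all blocks distance greater than $8(c+d)+30$.

The number of incoherent links is always odd. So a sign vector with
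$g(\sigma)\leq c+d$ has a coherent anchor and exactly one incoherent link. It is
therefore $\pm\sigma^l$ for some $l$, where $\sigma^l$ is the sign vector with
$\sigma_A=\sigma_Z=+$ whose $l$th link consists of sources. Each $\sigma^l$ is
acyclic, and $g(\sigma^l)=g_0+w_l$. Put $\Sigma_i=S(\sigma^{2i-1})$, which has
genus $c+d_{ii}$. By Lemma~\ref{lem:flip}, $S(\sigma^l)$ and $S(\sigma^{l+1})$
have a common stabilization of genus $g_0+\max(w_l,w_{l+1})$. So the stable genus
of $\Sigma_i$ and $\Sigma_j$ is at most $c+d_{ij}$.

Consider a path in $\FF_r$ with $r\leq c+d$. The open sets on which the various
sign vectors are valid cover the path. If two sign vectors are valid at the same
point, then so is every vector whose entries are taken from one or the other. It
follows that valid vectors at the two ends of the path are joined by a sequence
of vectors, consecutive ones differing in a single entry, all of which satisfy
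$g(\sigma)\leq r$ by Theorem~\ref{thm:inequality}. In such a sequence, the only
possible neighbors of $\sigma^l$ are $\sigma^{l-1}$ and $\sigma^{l+1}$.

Suppose that $\Sigma_i$ and $\Sigma_j$, $i<j$, have a common stabilization of
genus $r\leq c+d$. By Lemmas~\ref{lem:standard} and~\ref{lem:full}, such a
sequence joins $\sigma^{2i-1}$ to $\pm\sigma^{2j-1}$. The sign must be $+$, and
the sequence contains every $\sigma^l$ in between. Hence $r\geq c+d_{ij}$.

Finally, suppose that $\Sigma_i$ is stabilized, and put $r=c+d_{ii}$. By
Lemma~\ref{lem:span} and Theorem~\ref{thm:inequality}, a full collar of its
destabilization has a valid sign vector $\sigma$ with $g(\sigma)<r$. By
Lemma~\ref{lem:standard}, $\Sigma_i$ has one full collar for which $\sigma$ is
valid and another for which $\sigma^{2i-1}$ is valid. So these two vectors are
joined by a sequence as above. This is impossible, since every possible neighbor
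of $\sigma^{2i-1}$ has $g>r$.
\end{proof}

\end{document}
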